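\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\Dv}{{\rm Div}\,}
\newcommand{\cL}{{\cal L}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cG}{{\cal G}}
\newcommand{\bepr}{\noindent{\em Proof.} }
\newcommand{\enpr}{\hfill\rule{.5em}{.5em}\medskip}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]

\begin{document}

\title{A capacitary estimate of the pressure, and compactness of the density in viscous gas dynamics for every $\gamma>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a new a priori estimate for the isentropic Navier--Stokes system, valid in every space dimension and for every adiabatic exponent $\gamma>1$. Outside a set of arbitrarily small capacity, the pressure is square integrable, with a bound that involves only the energy and the dissipation.

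It follows that P.-L. Lions' compactness theorem for the density holds for all $\gamma>1$. In three dimensions it was known for $\gamma>\frac98$. The limit flow solves the equations up to a positive tensor due to concentration alone, and this tensor exerts no force when the limit pressure is square integrable.
\end{abstract}

\paragraph{Notations.} The domain is $Q=(0,T)\times\T^d$ with $d\ge2$. Integrals without a domain are over $\T^d$, and $\|\cdot\|_r$ is the norm of $L^r(\T^d)$. The row-wise divergence of a tensor is $\Dv$, and $\langle\cdot,\cdot\rangle$ is the duality over $\T^d$. We set $D=\partial_t+u\cdot\nabla$ and $\theta=1-\frac1\gamma$. The symbol $\lesssim$ hides a constant.

\section{Introduction}

The mass and momentum of an inviscid gas form a positive Divergence-free tensor. From this fact alone, Serre's Compensated Integrability \cite{S1} bounds the space-time integral of $\rho^{1/d}p$, and projective invariance \cite{S2} turns the bound into a dispersive estimate. Both apply to the Boltzmann equation, whose renormalized solutions conserve momentum up to a positive defect tensor \cite{LM}. As noted in \cite{S2}, viscosity destroys the positivity. Yet viscous gases are where an estimate of the pressure is most useful, since it is the first step towards the compactness of solutions. We consider the system
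\begin{equation}\label{NS}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_t(\rho u)+\Dv(\rho u\otimes u)+\nabla p=\Dv S(u),
\end{equation}
where $p=\rho^\gamma$ and $S(u)=\mu_1(\nabla u+\nabla u^T)+\mu_2(\dv u)I$, with $\mu_1>0$ and $2\mu_1+d\mu_2\ge0$.

Two phenomena may spoil the limit of a sequence of flows of bounded energy: the density may oscillate, and the energy may concentrate. The existing theory excludes concentration first, and only then treats oscillations. This requires a lower bound on $\gamma$, which for $d=3$ now stands at $\frac98$ \cite{LZ}.

We show that the two questions can be separated. Our main estimate (Theorem \ref{t:main}) says that for some $\alpha=\alpha(d,\gamma)>0$ and every $\lambda\ge1$, there is a function $\Theta:Q\to[0,1]$ such that
\begin{equation}\label{main}
\|1-\Theta\|_{L^2(0,T;H^1)}^2+\frac1{\lambda^2}\int_Q\Theta p^2\le C\lambda^{-2\alpha}.
\end{equation}
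The constant depends on the flow only through its energy and dissipation. The set $\{\Theta<\frac12\}$ is thus small in capacity, and not merely in volume. This is the smallness that a viscous stress cannot see, and it allows us to test the momentum equation with functions that avoid the concentrations. We deduce that {\em densities never develop oscillations, whatever $\gamma>1$ and $d\ge2$} (Theorem \ref{t:comp}). We also find that concentration is harmless when the limit pressure belongs to $L^2(Q)$, with no further bound on the sequence (Theorem \ref{t:force}).

\paragraph{Plan of the paper.} Section \ref{s:abs} builds $\Theta$ from the pressure at a fixed time. The equations of motion enter in Section \ref{s:gas}, which ends with the proof of (\ref{main}). Compactness and the Cauchy problem are treated in Section \ref{s:comp}. The Appendix contains a chain rule and the construction of approximate solutions.

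\paragraph{Warning.} We do not prove that the defect tensor vanishes. The unconditional existence of distributional solutions for $d=3$ and $\gamma\le\frac98$ is therefore not settled here. Our theorems concern sequences of {\em regular flows} (Paragraph \ref{ss:reg}). This class contains the classical solutions, as well as approximate solutions that exist globally for all data. We claim nothing about sequences of arbitrary weak solutions.

\section{A cut-off adapted to the pressure}\label{s:abs}

\subsection{State of the art}

For $d=3$, Lions \cite{L} proved compactness and existence when $\gamma\ge\frac95$. Feireisl, Novotn\'y \& Petzeltov\'a \cite{F,FNP} reached $\gamma>\frac32$. For $\gamma>\frac65$, Hu \cite{Hu} obtained solutions outside a closed exceptional set. Two recent works adapt Compensated Integrability to the viscous stress: Hong, Peng \& Zhu \cite{HPZ} treat $\gamma>\frac43$, and Liu \& Zhang \cite{LZ} treat $\gamma>\frac98$. The latter also prove compactness for every $\gamma>1$ under the {\em assumption} that $\rho u$ is bounded in $L^2H^{-1+\sigma}_{loc}$ for some $\sigma>0$. That assumption excludes concentration, and we make none of this kind.

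Several of our tools are borrowed. Heat flows with absorption and their universal bounds are classical, see \cite{BF}. Proposition \ref{p:com} uses Uchiyama's method for Carleson embeddings \cite{N}. Renormalization in the velocity appears in \cite{LV}, and estimates of time increments of the velocity go back to the theory of inhomogeneous fluids \cite{AKM}. The end of Paragraph \ref{ss:flux} is the argument of Lions and Feireisl, entered through a kernel as in Bresch \& Jabin \cite{BJ}.

\subsection{A heat flow with absorption}

In this section time is frozen. We fix $0<\epsilon<\theta/4$, $0<s_*\le1$ and $\lambda\ge1$. We take $0\le p\in L^{d/\epsilon}(\T^d)$ and $\rho=p^{1/\gamma}$. Constants depend only on $d,\gamma,\epsilon$. Let $z=z_s(x)$ solve
$$\partial_sz=\Delta z-az^2,\qquad z_0=p/\lambda,\qquad a(s):=s^{\epsilon-1/2}.$$
The variable $s$ is the square of a length. Comparison with the ODE gives
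$$0\le z_s\le\bar z_s:=s^{-1/2-\epsilon},\qquad az\le1/s.$$
Set $\cL=\partial_s-\Delta+2az$ and $\cL^\dagger=\partial_s+\Delta-2az$, so that $\frac d{ds}\int fg=\int(g\cL f+f\cL^\dagger g)$. Let $U_{s,\sigma}$ be the propagator of $\cL$ from $\sigma$ to $s$, and $U_s=U_{s,0}$. Its kernel lies between those of $(\sigma/s)^2e^{(s-\sigma)\Delta}$ and $e^{(s-\sigma)\Delta}$. We define
$$\Theta_s=U_{s_*,s}^*1\in[s^2,1],\qquad\Theta=\Theta_0,\qquad X^2=\lambda^{-2}\int\Theta p^2.$$

The relations $\cL\nabla z=0$ and $\cL z\ge0$, with H\"older's inequality, give
\begin{equation}\label{U}
U_s\nabla p=\lambda\nabla z_s,\qquad U_sp\le\lambda z_s,\qquad U_s\rho\le(\lambda z_s)^{1/\gamma}\le K_s:=(\lambda\bar z_s)^{1/\gamma}.
\end{equation}
The first identity is the reason for the construction: the weight $U_s$ turns the pressure force into an exact gradient. Note that $\int_0^sK_\sigma\,d\sigma\lesssim sK_s$ and $\int_0^sK_\sigma^2\,d\sigma\lesssim sK_s^2$.

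If primes refer to some $\lambda'\ge\lambda$, then
\begin{equation}\label{mono}
z'\le z,\qquad U'\ge U,\qquad\Theta'_s\ge\Theta_s,\qquad z_s\le z_s'+\lambda^{-1}U_s'p,
\end{equation}
the last inequality because $\cL'(z-z')=-a(z-z')^2\le0$. Finally $\cL z^2=-2|\nabla z|^2$, whence
\begin{equation}\label{X}
\int\Theta_sz_s^2\le X^2=\int z_{s_*}^2+2\int_0^{s_*}G\,ds,\qquad G(s):=\int\Theta_s|\nabla z_s|^2.
\end{equation}

\begin{prop}\label{p:loc}
For $0<\eta<1$ we have
\begin{equation}\label{grad}
|\nabla z_s|\le C_\eta s^{-1/2}z_s^{1-\eta}\bar z_s^\eta,\qquad|\nabla\Theta_s|\lesssim s^{-1/2}\Theta_s.
\end{equation}
If $\cL w=F$, and if $\|\cdot\|_{(s)}$ is the norm of $L^r(\Theta_sdx)$ with $r=1$ or $2$, then
\begin{equation}\label{sm}
\|\nabla w_s\|_{(s)}\lesssim\sup_{s/2\le\sigma\le s}\left(s^{-1/2}\|w_\sigma\|_{(\sigma)}+s^{1/2}\|F_\sigma\|_{(\sigma)}\right).
\end{equation}
In particular $\int\Theta_s(s|\nabla z_s|^2+s^2|\nabla^2z_s|^2)\lesssim X^2$.
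\end{prop}

\bepr For $0\le g\le M$, H\"older's inequality gives $|\nabla e^{\tau\Delta}g|\le C_\eta\tau^{-1/2}(e^{\tau\Delta}g)^{1-\eta}M^\eta$. Insert this in Duhamel's formula over $(s/2,s)$, and use $az\le1/s$ and $e^{(s-\sigma)\Delta}z_\sigma\le2z_s$. This proves the first bound. The second follows from $a|\nabla z|\lesssim s^{-3/2}$ and
\begin{equation}\label{dT}
\nabla\Theta_s=-2\int_s^{s_*}U_{\sigma,s}^*(a\Theta\nabla z)_\sigma\,d\sigma.
\end{equation}
Thus $\Theta_s(x)\le\Theta_s(y)e^{C|x-y|/\sqrt s}$, and $\Theta_\sigma$ is comparable to $\Theta_s$ for $s/2\le\sigma\le s$. Hence $\nabla e^{\tau\Delta}$ has norm $\lesssim\tau^{-1/2}$ in $L^r(\Theta_sdx)$ for $\tau\le s$, and Duhamel's formula gives (\ref{sm}). Apply it to $z$, then to $\nabla z$.\enpr

\subsection{Test functions}

Let $s\le s_*$ and $|h|\le\Theta_s$. We call $\psi_\sigma=U_{s,\sigma}^*h$, $0\le\sigma\le s$, the {\em extension} of $h$. It satisfies $\cL^\dagger\psi=0$ and $|\psi_\sigma|\le\Theta_\sigma$. Since $\|az\psi\|_2\le aX$, the energy estimate of the heat equation gives
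\begin{equation}\label{H1}
\sup_\sigma\|\nabla\psi_\sigma\|_2^2+\int_0^s\|\nabla^2\psi_\sigma\|_2^2\,d\sigma\lesssim\|\nabla h\|_2^2+s^{2\epsilon}X^2.
\end{equation}
With $h=1$ and $s=s_*$, and using (\ref{U}) and (\ref{dT}) for the second bound, we find
\begin{equation}\label{cut}
\|1-\Theta\|_{H^1}\lesssim s_*^\epsilon X,\qquad\int p|\nabla\Theta|\lesssim\lambda s_*^\epsilon X^2.
\end{equation}

\begin{prop}\label{p:sum}
If $|k_s|\le\Theta_s|\nabla z_s|$ and $\Phi_s=\int_s^{s_*}U_{\sigma,s}^*k_\sigma\,d\sigma$, then $\|\nabla\Phi_0\|_2\lesssim X$.
\end{prop}

\bepr We have $\cL^\dagger\Phi=-k$ and, by (\ref{grad}), $|\Phi_s|\lesssim s^{-\epsilon}\Theta_s$. Let $Z(s)=\int z^2|\Phi|^2$. Since $\cL^\dagger|\Phi|^2\ge-2\Phi\cdot k$,
$$-Z'\le2\int|\nabla z|^2|\Phi|^2+2\int z^2|\Phi|\,|k|\lesssim s^{-2\epsilon}G+s^{-1/2-\epsilon}\sqrt{ZG}.$$
Multiply by $s^{2\epsilon}$ and integrate by parts. The left side becomes $2\epsilon\int a^2Z\,ds$, which is therefore $\lesssim X^2$. So the source $2az\Phi-k$ has norm $\lesssim X$ in $L^2(ds\,dx)$, and the energy estimate concludes.\enpr

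The next statement says that the regions removed by the cut-off exert no net force.

\begin{prop}\label{p:com}
Let $\psi$ be the extension of a scalar $h$, and $B\in H^1(\T^d;\R^d)$. Then
\begin{equation}\label{com}
\left|\langle\nabla p,\psi_0B\rangle-\lambda\int h\,(e^{s\Delta}B)\cdot\nabla z_s\right|\lesssim\lambda X\|\nabla B\|_2.
\end{equation}
In particular $|\langle\nabla p,\Theta B\rangle|\lesssim\lambda X\|\nabla B\|_2$.
\end{prop}

\bepr With $B_\sigma=e^{\sigma\Delta}B$,
$$\frac d{d\sigma}\int\psi B_\sigma\cdot\nabla z=2\int\nabla z\cdot\left(\psi\Delta B_\sigma+(\nabla\psi\cdot\nabla)B_\sigma\right).$$
By (\ref{X}) and $\int\|\Delta B_\sigma\|_2^2d\sigma\le\|\nabla B\|_2^2$, it suffices to prove
\begin{equation}\label{carl}
\int_0^s\!\int\Theta_\sigma^{-1}|\nabla\psi_\sigma|^2|\nabla B_\sigma|^2\,d\sigma\lesssim\|\nabla B\|_2^2.
\end{equation}
Define $Y_\sigma=\int_\sigma^{s_*}r^{-1/2}e^{(r-\sigma)\Delta}(az\Theta)_r\,dr\le2\sigma^{-1/2}$. By (\ref{grad}) with $\eta=\frac12$, we have $a|\nabla z_r|\lesssim\sqrt{az}/r$. Cauchy--Schwarz in (\ref{dT}) then gives $|\nabla\Theta_\sigma|^2\lesssim\Theta_\sigma Y_\sigma/\sqrt\sigma$. The function $F=\psi^2/\Theta_\sigma+\Theta_\sigma+\sqrt\sigma\,Y$ takes values in $[0,4]$, and
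$$(\partial_\sigma+\Delta)F\ge2\Theta_\sigma\left|\nabla\frac\psi{\Theta_\sigma}\right|^2+\frac Y{2\sqrt\sigma}\gtrsim\frac{|\nabla\psi|^2}{\Theta_\sigma}.$$
To obtain (\ref{carl}), integrate the identity
$$\frac d{d\sigma}\int F|\nabla B_\sigma|^2=\int|\nabla B_\sigma|^2(\partial_\sigma+\Delta)F-2\int F|\nabla^2B_\sigma|^2.$$
For the last assertion take $h=1$, $s=s_*$, and use $\|z_{s_*}\|_2\le X$.\enpr

\begin{prop}\label{p:poinc}
For $g\in H^1$ and $s\le s_*$,
\begin{gather}
\int\rho\Theta g^2\lesssim K_s\left(\|g\|_2^2+s\|\nabla g\|_2^2\right),\label{P1}\\
\int\Theta_s(U_s\rho)g^2\lesssim\int\rho\Theta g^2+sK_s\|\nabla g\|_2^2.\label{P2}
\end{gather}
\end{prop}

\bepr Let $g_s=e^{s\Delta}g$, let $U_s(y,x)$ be the kernel of $U_s$, and set
$$N(s)=\iint\rho(x)U_s(y,x)|g(x)-g_s(y)|^2dx\,dy.$$
By (\ref{U}), $N'\le2K_s\|\nabla g\|_2^2+4\sqrt{K_sN}\,\|\Delta g_s\|_2$. Thus $N(s)\lesssim sK_s\|\nabla g\|_2^2$. The same bound holds with $g(y)$ in place of $g_s(y)$, because $U_s\rho\le K_s$. The measure $\rho(x)U_s(y,x)\Theta_s(y)$ has marginals $\rho\Theta$ and $\Theta_sU_s\rho\le K_s$, and both inequalities follow.\enpr

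\section{Application to viscous gas dynamics}\label{s:gas}

\subsection{Regular flows}\label{ss:reg}

The number $\epsilon=\epsilon(d,\gamma)$ will be fixed in Paragraph \ref{ss:end}. Put $n=\gamma d/\epsilon$. A {\em regular flow} is a pair with $0\le\rho\in L^\infty(0,T;L^n)$ and $u\in L^2(0,T;H^1)\cap L^6(Q)$ that solves
\begin{equation}\label{reg}
\partial_t\rho+\dv(\rho u)=-\kappa\rho,\qquad\partial_t(\rho u)+\Dv(\rho u\otimes u)+\nabla p=\Dv S+f-\kappa\rho u,
\end{equation}
with $p=\rho^\gamma$, for some $S,\kappa\in L^2(Q)$ and $f\in L^{6/5}(Q)$. The terms $\kappa$ and $f$ accommodate the approximate solutions. Let $\Gamma(t)=\|u\|_{H^1}+\|S\|_2+\|\kappa\|_2$. The {\em size} of the flow is
$$E=\sup_t\|p\|_1+\|\Gamma\|_{L^2(0,T)}+\|f\|_{L^{6/5}(Q)}.$$
From now on constants may also depend on $E$ and $T$. They never depend on $s_*$, or on the norms of $\rho$ in $L^n$ and of $u$ in $L^6$.

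By DiPerna \& Lions \cite{DL}, $Dp=-\gamma p(\dv u+\kappa)$. We show in the Appendix that for $\beta\in C_c^\infty(\R^d)$,
\begin{equation}\label{chain}
\partial_t(\rho\beta(u))+\dv(\rho\beta(u)u)=\nabla\beta(u)\cdot(\Dv S-\nabla p+f)-\kappa\rho\beta(u).
\end{equation}
This equation may be tested with bounded functions in $H^1(Q)$.

We apply Section \ref{s:abs} at each time and write $\cX(\lambda)=\|X\|_{L^2(0,T)}$. Since $p\in L^\infty L^{d/\epsilon}$ and $\partial_tp\in L^2H^{-1}$, Duhamel's formula bounds $|z_s|$, $|\nabla z_s|$ and $\|\partial_tz_s\|_{L^2(Q)}$ by flow-dependent multiples of $s^{-\epsilon/2}$, $s^{-(1+\epsilon)/2}$ and $s^{-1/2}$. Multiplied by $a$, these are integrable at $s=0$. The extensions used below are thus Lipschitz in $x$ and belong to $H^1(Q)$, and our calculations in $s$ are valid down to $s=0$.

\subsection{Transport of the cut-off}

Let $v_s=e^{s\Delta}u$ and $\cD=\partial_t+v_s\cdot\nabla$, so that $\cD=D$ at $s=0$.

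\begin{prop}
For almost every $t$, and with $N=N(d)\ge1$,
\begin{gather}
\int\Theta_s\left(|\cD z_s|+\sqrt s\,|\cD\nabla z_s|\right)\lesssim\Gamma X,\qquad\int z_s|\cD\Theta_s|\lesssim s^{-\epsilon}\Gamma X,\label{T1}\\
|\cD\Theta_s|\lesssim s^{-N}\Gamma(1+X)\Theta_s.\label{T2}
\end{gather}
If $\psi$ is the extension of a time-dependent $h$, then
\begin{equation}\label{T3}
\int\rho\,|D\psi_0-U_s^*\cD h|\lesssim\sqrt s\,K_s\Gamma\,(X+\|\nabla h\|_2).
\end{equation}
\end{prop}

\bepr We have $\lambda\partial_tz_s=-U_s(u\cdot\nabla p+\gamma p(\dv u+\kappa))$. Test this with any $|h|\le\Theta_s$ and use (\ref{com}) with $B=u$. We get $\int\Theta_s|\cD z_s|\lesssim\Gamma X$. Next $\cL\cD z=-2\nabla v:\nabla^2z$. So (\ref{sm}) with $r=1$ bounds $\nabla\cD z$, and hence $\cD\nabla z=\nabla\cD z-(\nabla v)^T\nabla z$.

An extension satisfies
$$\cL^\dagger\cD\psi=F:=2a\psi\,\cD z+2\Delta v\cdot\nabla\psi+2\nabla v:\nabla^2\psi.$$
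By the above and (\ref{H1}), $\int_0^s\|F_\sigma\|_1^2d\sigma\lesssim\Gamma^2(X+\|\nabla h\|_2)^2$. Duhamel's formula and (\ref{U}) bound the left side of (\ref{T3}) by $\int_0^sK_\sigma\|F_\sigma\|_1d\sigma$, which proves (\ref{T3}). For $\psi=\Theta$, the inequality $U_{\sigma,s}z_s\le\bar z_\sigma$ gives likewise $\int z_s|\cD\Theta_s|\le\int_s^{s_*}\bar z_\sigma\|F_\sigma\|_1d\sigma\lesssim s^{-\epsilon}\Gamma X$.

Finally, by parabolic smoothing, two derivatives of $z_\sigma$ and $\Theta_\sigma$ are uniformly bounded by a negative power of $\sigma$. The same holds for $\nabla v$, $\Delta v$ and $\cD z$, with an extra factor $\Gamma(1+X)$. So $\|F_\sigma\|_\infty\lesssim\sigma^{-C(d)}\Gamma(1+X)$ when $\psi=\Theta$, and (\ref{T2}) follows from $\Theta_s\ge s^2$.\enpr

\subsection{One scale and one level}

In view of (\ref{X}) we must estimate $\nabla z_s$, which by (\ref{U}) is an average of the pressure force. The viscous force is taken care of by Proposition \ref{p:sum}. We now show that inertia is negligible.

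Set $\nu=\theta^2/(32N)$ and $\alpha=\nu/20$. For $0<s<s_*$ define
$$\ell=\sqrt s,\qquad P=\lambda/\ell,\qquad W=P^\nu,\qquad H=P^{\nu/10},\qquad R=P^{\alpha\nu/100}.$$
We write $A\lessapprox B$ for $A\lesssim P^{C\epsilon}B$, where the $C$ in the exponent is absolute. For instance $\ell\bar z_s\lessapprox1$ and $\ell K_s\lessapprox\lambda P^{-\theta}$. One prime refers to the parameter $\lambda'=R\lambda$, and two primes to $\lambda''=H\lambda$.

Let $\chi\ge0$ be smooth and supported in $(\frac12,2)$, with $\sum_{\zeta\in2^\Z}\chi(\cdot/\zeta)=1$. For a dyadic level $\zeta\in[P^{-\theta/2},2\bar z_s]$, put
$$h=s\,\chi(z_s/\zeta)\,\Theta_s\nabla z_s,\qquad\varphi=U_s^*h,\qquad A=\{\zeta/2<z_s<2\zeta\},\qquad L=(\lambda\zeta)^\theta.$$
Then $\lambda^\theta P^{-\theta/2}\le L\lessapprox P^\theta$.

\begin{prop}\label{p:key}
For $\lambda$ large enough, depending on $d,\gamma,T$,
$$\frac1\lambda\left|\int_0^T\langle\nabla p-\Dv S,\varphi\rangle\,dt\right|\lesssim P^{-\epsilon^2}\frac{1+\cX}\lambda+P^{C\epsilon}{\cal E},$$
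where
$${\cal E}=\frac{\cX^2}R+\cX'^2+\frac{R^4\cX''}\lambda+P^{-\nu/4}(1+\cX+\cX'').$$
\end{prop}

The proof occupies this paragraph and the next. A pressure gradient of the size measured by $h$ would change the velocity by much more than $W$ during the time
$$\tau:=WR\ell/L\le WRP^{-\theta/2}.$$
Here we treat the particles whose velocity does not change that much. The next paragraph shows that the others are rare.

\paragraph{Bounds on $\varphi$.} By (\ref{grad}) with $\eta=\epsilon$, we have $|\nabla z_s|\lessapprox\zeta/\ell$ on $A$. Proposition \ref{p:loc} and (\ref{T1}) then give
$$|h|\lesssim s^{-\epsilon}\Theta_s,\quad|h|\lessapprox\ell\zeta\Theta_s{\bf1}_A,\quad\|h\|_2\lesssim\ell X,\quad\|\nabla h\|_2\lessapprox X,\quad\|\cD h\|_1\lessapprox\ell\Gamma X.$$
Moreover $\zeta^2\int_A\Theta_s\lesssim X^2$ and $\zeta|A|\lesssim1/\lambda$. Using (\ref{U}), (\ref{T3}) and $\rho\le P^{1-\theta}+P^{-\theta}p$, we infer
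\begin{equation}\label{phi}
\begin{gathered}
\|\rho\varphi\|_1\lessapprox\min\left(\lambda\ell X^2/L,\,P^{-\theta}\right),\qquad\|\rho D\varphi\|_1\lessapprox\lambda P^{-\theta}\Gamma X,\\
\|\rho\varphi\|_2\lessapprox\lambda P^{-\theta}X,\qquad\|\varphi\|_{L^6(Q)}\lessapprox(\ell\cX)^{1/3}.
\end{gathered}
\end{equation}

\paragraph{Moving frames.} We take $\lambda$ so large that $\tau\le T$. Split $(0,T)$ into equal intervals of length between $\tau/2$ and $\tau$. In each of them pick a generic time $t_j$ at which $X^2$ and $\Gamma^2$ are at most three times their mean values. The $t_j$ cut $(0,T)$ into {\em windows} $J$ of length at most $2\tau$. For $t\in J$, let $t^*$ be the left end of $J$, or its right end if $J$ is the first window. Then
$$\tau\sum_jX(t_j)^2\lesssim\cX^2,\qquad\int_0^T\Gamma(t^*)^2dt\lesssim1.$$
Choose $\omega\in C_c^\infty(\R^d)$ whose $\Z^d$-translates sum to $1$, and $\beta\in C_c^\infty(\R^d;\R^d)$ with $\beta(\xi)=\xi$ near the support of $\omega$. For $w\in W\Z^d$ set
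$$u_w(t,x)=u(t^*,x-(t-t^*)w),\qquad\omega_w=\omega\Big(\frac{u_w-w}W\Big),$$
$$\Xi=\sum_w\omega_w\,(\nabla\beta)^T\Big(\frac{u-w}W\Big).$$
At each point this sum has a bounded number of terms, and $\sum_w\|\nabla\omega_w\|_2^2\lesssim\Gamma(t^*)^2/W^2$. Hence $|\Xi|\lesssim1$ and $\|\nabla\Xi\|_{L^2(Q)}\lesssim1/W$.

Write (\ref{chain}) for $W\beta((u-w)/W)$ and test it with $\omega_w\varphi$ over each window. Note that $D\omega_w=(u-w)\cdot\nabla\omega_w$, and that $|u-w|\lesssim W$ wherever this term occurs. Summing over $w$ and $J$, we obtain
\begin{multline*}
\left|\int_0^T\langle\nabla p-\Dv S,\Xi\varphi\rangle dt\right|\lesssim W\sum_j\|\rho\varphi(t_j)\|_1+W\sup_t\|\rho\varphi\|_1\\
+W\|\rho D\varphi\|_{L^1(Q)}+W\|\rho\varphi\|_{L^2(Q)}+\|\varphi\|_{L^6(Q)}.
\end{multline*}
By (\ref{phi}) and the choice of $\tau$, the right side is $\lessapprox\lambda(\cX^2/R+P^{-\nu}(1+\cX))\lesssim\lambda{\cal E}$.

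\paragraph{The remainder.} We control $(I-\Xi)\varphi$ by
$$\cB=\zeta^2\int_0^T\!\!\int_A\Theta_s\,e^{3s\Delta}|I-\Xi|.$$
Applying (\ref{com}) to the components of $s^\epsilon h$, we get
$$\frac1\lambda\left|\int_0^T\langle\nabla p,(I-\Xi)\varphi\rangle dt\right|\lessapprox\cB+\cX/W.$$
For the viscous term, let $\varphi_\sigma=U_{s,\sigma}^*h$ and $s_1=sP^{-\epsilon}/2$. Then
$$\nabla\varphi=U_{s_1}^*\nabla\varphi_{s_1}-2\int_0^{s_1}U_\sigma^*(a\,\varphi_\sigma\otimes\nabla z_\sigma)\,d\sigma.$$
The integral has $L^2$ norm $\lesssim(s_1/s)^\epsilon X\le P^{-\epsilon^2}X$. For the first term we use Duhamel's formula, together with $|\varphi_\sigma|\le e^{(s-\sigma)\Delta}|h|$, $az\le1/\sigma$ and $|\nabla e^{r\Delta}g|\lesssim r^{-1/2}e^{2r\Delta}|g|$. We obtain $|U_{s_1}^*\nabla\varphi_{s_1}|\lesssim s_1^{-1/2}e^{3s\Delta}|h|$. Therefore
$$\|\nabla((I-\Xi)\varphi)\|_{L^2(Q)}\lesssim P^{-\epsilon^2}\cX+P^{C\epsilon}(\cB^{1/2}+1/W).$$
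Since $P^{C\epsilon}\cB^{1/2}/\lambda\le P^{(2C+1)\epsilon}\cB+P^{-\epsilon}/\lambda^2$, Proposition \ref{p:key} is reduced to the inequality $\cB\lessapprox{\cal E}$.

\subsection{Particles that change velocity}

Let $V=W/R$. For $k=1,2,3$, take a smooth $\eta_k:\R^d\to[0,1]$, equal to $1$ for $|\xi|\le k\sqrt d$ and to $0$ for $|\xi|\ge(k+1)\sqrt d$. The index $i$ runs over the pairs $(w,w')\in W\Z^d\times V\Z^d$ with $|w-w'|\le C_1W$, where $C_1$ is a large constant. Each $w'$ belongs to a bounded number of pairs. Define
$$g_i=\eta_1\Big(\frac{u-w'}V\Big)\left(1-\eta_3\Big(\frac{u_w-w'}V\Big)\right),\qquad\cG(t)=\sum_i\|g_i(t)\|_{H^1}^2.$$
Then
\begin{equation}\label{g}
\sum_ig_i^2\lesssim1,\qquad|I-\Xi|\lesssim\frac1R+\sum_ig_i^2,\qquad\int_0^T\cG\,dt\lesssim V^{-2}.
\end{equation}
Indeed, if $\sum g_i^2<1$ at some point, then $|u_w-u|\lesssim V$ there for every $w$ that contributes to $\Xi$. Replacing $u_w$ by $u$ turns $\Xi$ into $I$, which proves the second bound. In the third one, the gradients are bounded by finite overlap. Besides, where $g_i\ne0$, either $|u|\ge V/2$, or $|u_w|\ge V/2$ and $i$ is one of the boundedly many pairs with $|w'|\le3\sqrt d\,V$. This bounds the $L^2$ norms.

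By (\ref{g}) and Poincar\'e's inequality for the heat kernel,
\begin{equation}\label{B1}
\cB\lessapprox\frac{\cX^2}R+V^{-2}+\int_0^Tb(t)\,dt,\qquad b(t):=\zeta^2\int_A\Theta_s\sum_ig_i^2\lesssim\frac\zeta\lambda.
\end{equation}

\paragraph{From volume to mass.} The part of $A$ where $z_s'\ge z_s/2$ contributes $\lesssim X'^2$ to $b$. On the rest of $A$, (\ref{mono}) gives $\zeta\lesssim U_s'p/\lambda$. We also have $p\le R^2L\rho+p^2/(\lambda\zeta R^2)$, as one sees by comparing $p$ with $\lambda\zeta R^2$. Using (\ref{mono}) again, we obtain
\begin{equation}\label{B2}
b\lesssim X'^2+\frac{\zeta LR^2}\lambda M,\qquad M(t):=\sum_i\int\Theta_s''(U_s''\rho)g_i^2.
\end{equation}

\paragraph{The balance of mass in a moving frame.} Fix a generic $t\in J$. For $t'\in J$ set
$$B_i(t',x)=(e^{s\Delta}g_i(t))(x+(t-t')w),\qquad m(t')=\sum_i\int\rho\Theta''\,\eta_2\Big(\frac{u-w'}V\Big)B_i^2,$$
where $\rho,u,\Theta''$ are taken at time $t'$. We write $K''=K_s''$ and $\cG=\cG(t)$. Inequality (\ref{P1}) holds for translates as well, and gives
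$$\int\rho\Theta''|g-e^{s\Delta}g|^2\lesssim sK''\|\nabla g\|_2^2,\qquad\int\rho\Theta''|\nabla e^{s\Delta}g|^2\lesssim K''\|\nabla g\|_2^2.$$
At time $t$, the factor $\eta_2$ equals $1$ where $g_i\ne0$. At time $t^*$, it vanishes where the translate of $g_i(t)$ is non-zero. Together with (\ref{P2}), this yields
\begin{equation}\label{ends}
M(t)\lesssim m(t)+sK''\cG,\qquad m(t^*)\lesssim sK''\cG.
\end{equation}
By (\ref{chain}),
\begin{multline*}
\frac{dm}{dt'}=\langle\Dv S-\nabla p+f,\Theta''{\bf B}\rangle\\
+\sum_i\int\rho\eta_2\left(B_i^2D\Theta''+2\Theta''B_i(u-w)\cdot\nabla B_i-\kappa\Theta''B_i^2\right),
\end{multline*}
where ${\bf B}=V^{-1}\sum_iB_i^2(\nabla\eta_2)((u-w')/V)$. This field satisfies
$$|{\bf B}|\lesssim V^{-1},\qquad\|{\bf B}\|_6\lesssim V^{-1}\cG^{1/6},\qquad\|\nabla{\bf B}\|_2\lesssim V^{-1}(\cG^{1/2}+\Gamma/V).$$
We bound the terms one by one.
\begin{itemize}
\item By Proposition \ref{p:com} and (\ref{cut}), the bracket is
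$$\lesssim(\Gamma+\lambda''X'')\|\nabla{\bf B}\|_2+\Gamma X''/V+\|f\|_{6/5}\|{\bf B}\|_6.$$
\item For $D\Theta''$, use (\ref{T3}) with $h=\Theta''_{s_0}$ at the scale $s_0=\min(s_*,P^{-\theta/2N})$. If $s_0=s_*$ then $\cD h=0$, and otherwise (\ref{T2}) applies. Since $\sqrt{s_0}K''_{s_0}\le\lambda''s_0^{\theta/4}\le\lambda''P^{-4\nu}$, this term is
$$\lesssim rm+\lambda''P^{-4\nu}\Gamma X'',\qquad r(t'):=P^{\theta/2}\Gamma(1+X'').$$
\item The transport term is $\lesssim m/\tau+\tau W^2K''\cG$.
\item Separating $\rho\le P^{1-\theta}$ from its complement, the last term is
$$\lesssim m/\tau+\tau P^{1-\theta}\Gamma^2+\lambda''P^{-\theta}\Gamma X''.$$
\end{itemize}
Call a window {\em good} if $\int_Jr\le1$. In a good window we apply Gronwall's lemma between $t^*$ and $t$, and use (\ref{ends}). We then integrate in $t$ and sum over the good windows. By (\ref{g}) and H\"older's inequality,
\begin{multline*}
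\int_{\rm good}M\,dt\lesssim\frac{sK''}{V^2}+\tau\Big(\frac{1+\lambda''\cX''}{V^2}+\frac{\cX''}V+V^{-4/3}\\
+\lambda''P^{-4\nu}\cX''+\tau R^2K''+\tau P^{1-\theta}\Big).
\end{multline*}
The definitions give
$$\frac{\zeta LR^2}\lambda\,\tau\lessapprox\frac{VR^4}\lambda,\qquad\frac{\zeta LR^2}\lambda\,sK''\lessapprox HR^2,\qquad\tau(K''+P^{1-\theta})\lessapprox\lambda WRHP^{-\theta/2}.$$
Since $\theta\ge32\nu$, $H=P^{\nu/10}$ and $R\le P^{\nu/100}$, we conclude that
$$\frac{\zeta LR^2}\lambda\int_{\rm good}M\,dt\lessapprox\frac{R^4\cX''}\lambda+P^{-\nu/4}(1+\cX'').$$
The other windows have total length $\lesssim\tau\int_0^Tr\lesssim\tau P^{\theta/2}(1+\cX'')$. On them we use $b\lesssim\zeta/\lambda$. Because $\zeta\ell/L\lessapprox P^{-\theta}$, they contribute $\lessapprox WRP^{-\theta/2}(1+\cX'')$. With (\ref{B1}) and (\ref{B2}), this proves $\cB\lessapprox{\cal E}$, and Proposition \ref{p:key}.\enpr

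\subsection{The estimate of the pressure}\label{ss:end}

By (\ref{U}), $\langle\nabla p,\varphi\rangle=\lambda\int h\cdot\nabla z_s$. We sum Proposition \ref{p:key} over the $O(1+\log P)$ levels $\zeta$ and integrate against $ds/s$. The viscous terms add up to $\lambda^{-1}\int_QS:\nabla\Phi_0$ with $\Phi$ as in Proposition \ref{p:sum}, which is $\lesssim\cX/\lambda$. The levels we have left out lie in $\{z_s\le4P^{-\theta/2}\}$. By (\ref{grad}), they contribute $\lessapprox P^{-\theta/2}$ to $sG(s)$. Since $\int_0^1P^{-c}\,ds/s=2\lambda^{-c}/c$ for $c>0$, (\ref{X}) gives
\begin{equation}\label{rec}
\cX(\lambda)^2\lesssim y(\lambda)^2+\frac{1+\cX(\lambda)}\lambda+\int_0^{s_*}P^{C\epsilon}{\cal E}\,\frac{ds}s,\qquad y(\lambda):=\|z_{s_*}\|_{L^2(Q)}.
\end{equation}

Let ${\cal A}=\sup_{\lambda\ge\lambda_0}\lambda^\alpha\cX(\lambda)$. It is finite, because $\cX(\lambda)\le\|p\|_{L^2(Q)}/\lambda$. With $c=\alpha^2\nu/100$, we have $R^{-\alpha}=P^{-c}$, and
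$$\lambda^{2\alpha}{\cal E}\lesssim{\cal A}^2R^{-2\alpha}+{\cal A}R^4H^{-\alpha}+P^{2\alpha-\nu/4}(1+{\cal A})\lesssim P^{-2c}(1+{\cal A}^2).$$
We now fix $\epsilon<\theta/4$ so that $C\epsilon\le c$. Then (\ref{rec}) implies
$${\cal A}^2\lesssim\sup_{\lambda\ge\lambda_0}\lambda^{2\alpha}y(\lambda)^2+1+{\cal A}+\lambda_0^{-c}{\cal A}^2.$$
For $\lambda_0=\lambda_0(d,\gamma,E,T)$ large, the last term is absorbed. Uniformly in $s_*$, we have thus proved
\begin{equation}\label{top}
\sup_{\lambda\ge\lambda_0}\lambda^\alpha\cX(\lambda)\lesssim1+\sup_{\lambda\ge\lambda_0}\lambda^\alpha y(\lambda).
\end{equation}
When $s_*=1$ we have $z_1\le1$, so that $y(\lambda)^2\lesssim1/\lambda$. Recalling (\ref{cut}), and using the cut-off attached to $\lambda_0$ when $\lambda\le\lambda_0$, we arrive at our main result.

\begin{thm}\label{t:main}
Let $d\ge2$ and $\gamma>1$. There is $\alpha=\alpha(d,\gamma)>0$ with the following property. For every regular flow of size at most $E$ and every $\lambda\ge1$, there is a function $\Theta:Q\to[0,1]$ such that
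$$\|1-\Theta\|_{L^2(0,T;H^1)}^2+\frac1{\lambda^2}\int_Q\Theta p^2\le C(d,\gamma,E,T)\,\lambda^{-2\alpha}.$$
\end{thm}

\paragraph{Comments.}
\begin{enumerate}
\item The proof uses neither the kinetic energy nor the relation between $S$ and $\nabla u$. It applies to any square integrable stress.
\item In this generality the power $p^2$ is optimal. Indeed $u=0$, $S=pI$ is a regular flow for every smooth $p(x)\ge0$. Take $p(x)=p_1(jx)$ with $j\to\infty$, where $p_1$ has unit norm in $L^2$ and a large norm in $L^r$ for a given $r>2$.
\item The hypothesis $\gamma>1$ enters through $\ell K_s\lessapprox\lambda P^{-\theta}$. At the length $\ell$ where the cut-off acts, the sound speed is large, so that inertia is small compared with the pressure.
\end{enumerate}

\section{Compactness}\label{s:comp}

We call {\em approximating sequence} a sequence of regular flows $(\rho_j,u_j)$ with $S_j=S(u_j)$, whose sizes and kinetic energies $\sup_t\int\rho_j|u_j|^2$ are bounded, and such that
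$$f_j\to0\ \hbox{ in }L^{6/5}(Q),\qquad\kappa_j\rho_j(1+|u_j|)\to0\ \hbox{ in }L^1(Q),\qquad\rho_j(0)\to\rho_0\ \hbox{ in }L^1.$$
An example is a sequence of classical solutions of (\ref{NS}) with bounded energy and $\rho_j(0)\to\rho_0\ne0$ in $L^1$. After extraction, $\rho_j(t)\rightharpoonup\rho(t)$ in $L^\gamma$ for every $t$, and $u_j\rightharpoonup u$ in $L^2H^1$. Overlines denote weak limits.

\begin{thm}\label{t:comp}
Let $d\ge2$ and $\gamma>1$. Along an approximating sequence, $\rho_j\to\rho$ and $\rho_ju_j\to\rho u$ strongly in $L^1(Q)$. The limit is a renormalized solution of the continuity equation. The tensors $\rho_ju_j\otimes u_j+p_jI$ converge in measure to $\rho u\otimes u+\rho^\gamma I$, and
\begin{equation}\label{def}
\partial_t(\rho u)+\Dv(\rho u\otimes u+\Sigma)+\nabla\rho^\gamma=\Dv S(u),
\end{equation}
where their concentration defect $\Sigma$ is a positive semi-definite measure, bounded uniformly in time.
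\end{thm}

\subsection{The effective viscous flux}\label{ss:flux}

Let $T_k$ be smooth, with $0\le T_k'\le1$, $T_k(r)=r$ for $r\le k$, and $T_k$ constant for $r\ge2k$. We fix $k$, drop the index $j$, and set $b=T_k(\rho)$ and
$$\psi=-\int_0^\sigma\nabla e^{s\Delta}b\,ds,\qquad\hbox{so that}\qquad\dv\psi=b-e^{\sigma\Delta}b.$$
Then $|\psi|\lesssim\sqrt\sigma$ and $\|\nabla\psi\|_4\lesssim1$. The function $\partial_tb+\dv(bu)$ is bounded in $L^2(Q)$, and the commutator of $u$ with $\nabla^2e^{s\Delta}$, applied to $b$, has $L^2$ norm $\lesssim s^{-1/2}\Gamma$. Hence $\|D\psi\|_{L^2(Q)}\lesssim\sqrt\sigma$.

Take $\Theta$ with $s_*=1$ and $\lambda\ge\lambda_0$. By Theorem \ref{t:main}, (\ref{cut}) and (\ref{T3}),
$$\|(p+\rho)\Theta\|_{L^2(Q)}+\|\nabla\Theta\|_{L^2(Q)}+\int_Q(p|\nabla\Theta|+\rho|D\Theta|)\le C_\lambda.$$
Write (\ref{chain}) for $V\beta(u/V)$, where $V\ge1$ is now a free parameter and $\beta(\xi)=\xi$ for $|\xi|\le1$. Test it with $\Theta\psi$ over $Q_t=(0,t)\times\T^d$. The terms that do not contain $\nabla\psi$, once $D\psi$ is kept together, are at most $C_\lambda V\sqrt\sigma$. In the remaining ones, replacing $\nabla\beta$ by $I$ costs $C_\lambda V^{-1/2}$, because $|\{|u|>V\}|\lesssim V^{-2}$. Replacing $\Theta S$ by $S$ costs $C\|1-\Theta\|_{L^4(Q)}\lesssim\lambda^{-\alpha/2}$. With $\bar\mu=2\mu_1+\mu_2>0$, we obtain
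$$\left|\int_{Q_t}(\Theta p-\bar\mu\,\dv u)(b-e^{\sigma\Delta}b)\right|\le C_\lambda(V\sqrt\sigma+V^{-1/2})+C\lambda^{-\alpha/2}.$$

Let $p^M=\min(p,M)$ with $M\ge(2k)^\gamma$. Then $\int_Q\Theta(p-p^M)\le C_\lambda/M$, and
$$(p^M(x)-p^M(y))(b(x)-b(y))\ge|b(x)-b(y)|^{\gamma+1}.$$
Symmetrizing with respect to the heat kernel and using Jensen's inequality, we find
$$\int\Theta p^M(b-e^{\sigma\Delta}b)\ge\frac12\int\Theta|b-e^{\sigma\Delta}b|^{\gamma+1}-CM\sqrt\sigma\,\|\nabla\Theta\|_2.$$
We remove $\Theta$ from the right side at the cost $C\lambda^{-\alpha}$. By the Aubin--Lions lemma, $e^{\sigma\Delta}T_k(\rho_j)$ converges strongly. We let successively $j\to\infty$, $\sigma\to0$, $V,M\to\infty$ and $\lambda\to\infty$. Writing $\overline{T_k}$ for the weak limit of $T_k(\rho_j)$, we get
\begin{equation}\label{EF}
\limsup_j\int_{Q_t}|T_k(\rho_j)-\overline{T_k}|^{\gamma+1}\le2\bar\mu\lim_j\int_{Q_t}(T_k(\rho_j)-\overline{T_k})\,\dv u_j.
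\end{equation}

From here on we follow \cite{F}. Since $\gamma+1>2$, the left side of (\ref{EF}) is bounded uniformly in $k$. Also $\|\rho_j-T_k(\rho_j)\|_1\lesssim k^{1-\gamma}$, so that $\overline{T_k}\to\rho$ in $L^1$. The bounded function $\overline{T_k}$ solves
$$\partial_t\overline{T_k}+\dv(\overline{T_k}u)=F_k:=\overline{(T_k(\rho)-\rho T_k'(\rho))\dv u},\qquad\overline{T_k}(0)=T_k(\rho_0),$$
and this equation may be renormalized \cite{DL}. For $k\ge2M$,
$$\int_{\{\overline{T_k}\le M\}}|F_k|\lesssim k\limsup_j|\{\rho_j\ge k,\ \overline{T_k}\le M\}|^{1/2}\lesssim k^{(1-\gamma)/2}.$$
Letting $k\to\infty$, we see that $\rho$ is a renormalized solution with datum $\rho_0$.

The function $L_k(r)=r\int_1^rT_k(\xi)\xi^{-2}d\xi$ is convex and affine at infinity, and $rL_k'-L_k=T_k$. Compare the balances of $\int L_k(\rho_j)$ and $\int L_k(\rho)$. The terms in $\kappa_j$ are $O(\int_Q|\kappa_j|(\rho_j+\sqrt{\rho_j}))$ and tend to zero. By convexity, for almost every $t$,
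$$\lim_j\int_{Q_t}T_k(\rho_j)\dv u_j\le\int_{Q_t}T_k(\rho)\dv u.$$
The right side of (\ref{EF}) is therefore $\lesssim\|T_k(\rho)-\overline{T_k}\|_{L^2(Q)}$. This difference tends to zero in $L^1$ as $k\to\infty$. It is bounded in $L^{\gamma+1}$, because $|T_k(\rho_j)-T_k(\overline{T_l})|\le|T_l(\rho_j)-\overline{T_l}|$ for $l\ge2k$. Hence it tends to zero in $L^2$, and $\rho_j\to\rho$ in $L^1(Q)$.

Finally, $\|(\rho_j-T_k(\rho_j))u_j\|_1\lesssim k^{(1-\gamma)/2}$. So $\rho_ju_j\rightharpoonup\rho u$, and this sequence is equicontinuous in $L^1(Q)$ under spatial translations. By (\ref{reg}), its time derivative is bounded in $L^1W^{-1,1}$. It thus converges strongly. Then $u_j\to u$ in measure on $\{\rho>0\}$, while $\rho_j|u_j|^2\to0$ in measure on $\{\rho=0\}$. Fatou's lemma gives $\Sigma\ge0$, and Theorem \ref{t:comp} is proved.\enpr

\subsection{The defect tensor}

\begin{thm}\label{t:force}
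If the limit density in Theorem \ref{t:comp} belongs to $L^{2\gamma}(Q)$, then $\Dv\Sigma=0$. Hence $(\rho,u)$ solves (\ref{NS}) in the sense of distributions.
\end{thm}

\bepr We use the freedom in $s_*$. Fix $s_*$ and $\lambda$. By (\ref{mono}), the flow with index $j$ satisfies, for $\lambda'\ge\lambda$,
$$\lambda z_{s_*}\le e^{s_*\Delta}p_j^M+U_{s_*}'(p_j-p_j^M)+\lambda z_{s_*}'.$$
The last term is at most $Cs_*^{-d/2}\lambda/\lambda'$. The middle one has norm at most $C_{\lambda'}s_*^{-2}/M$ in $L^1(Q)$, by Theorem \ref{t:main} and the lower bound $s_*^2$ on its weight at the scale $s_*$. Since $z_{s_*}\le\bar z_{s_*}$ and $p_j^M\to p^M$ in $L^2(Q)$, we find $\limsup_jy_j(\lambda)\le\|p\|_{L^2(Q)}/\lambda$.

Now $y_j$ is non-increasing and $y_j(\lambda)\lesssim s_*^{-d/2}/\lambda$. So only finitely many dyadic values of $\lambda$ matter on the right side of (\ref{top}). Thus $\limsup_j\cX_j(\lambda_0)$ is bounded independently of $s_*$, and we may let $s_*=s_j\to0$ slowly enough that $\cX_j(\lambda_0)$ stays bounded.

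Let $\Theta_j$ be the corresponding cut-offs. Then $\Theta_jp_j$ is bounded in $L^2(Q)$, and by (\ref{cut}) and (\ref{T3}),
$$\|1-\Theta_j\|_{L^2H^1}+\int_Q(p_j|\nabla\Theta_j|+\rho_j|D\Theta_j|)\to0.$$
In particular $\Theta_jp_j\to p$ in $L^1(Q)$. Write (\ref{chain}) for $V\beta(u_j/V)$ and test it with $\Theta_j\phi$, where $\phi\in C_c^\infty(Q;\R^d)$. The terms containing $\nabla^2\beta$ or $\nabla\beta-I$ are $O(1/V)$, uniformly in $j$. The inertial terms are dominated by $CV^2\rho_j$ and converge in measure. Let $j\to\infty$, and then $V\to\infty$.\enpr

\subsection{The Cauchy problem}

\begin{thm}\label{t:cauchy}
Let $d\ge2$ and $\gamma>1$. Let $(\rho_0,m_0)$ have positive mass and finite energy $E_0=\int(\frac{|m_0|^2}{2\rho_0}+\frac{\rho_0^\gamma}{\gamma-1})$. There is a global pair $(\rho,u)$ with these data that solves the continuity equation in the renormalized sense, solves (\ref{def}) with some $\Sigma\ge0$, and satisfies
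$$\int\Big(\frac12\rho|u|^2+\frac{\rho^\gamma}{\gamma-1}\Big)(t)+\int_0^t\!\int S(u):\nabla u\le E_0\qquad\hbox{for a.e. }t.$$
It obeys (\ref{main}) for every $T$ and $\lambda$. It is a distributional solution of (\ref{NS}) on every interval $(0,T)$ where $\rho\in L^{2\gamma}(Q)$.
\end{thm}

\bepr The Appendix provides an approximating sequence, defined for all times, which satisfies the energy inequality. Apply Theorems \ref{t:comp} and \ref{t:force} with a diagonal argument in $T$. Estimate (\ref{main}) passes to the limit by Egorov's theorem, since along a subsequence $p_j\to p$ almost everywhere and the cut-offs converge weakly.\enpr

\subsection*{Appendix A: Proof of (\ref{chain})}

Let ${\cal V}=L^2H^1\cap L^6(Q)$. As $n\ge6$, we have $\partial_t(\rho u)\in{\cal V}'$. Also $\rho u\in L^3$ and $\kappa\rho\in L^{3/2}$, so that $\partial_t\rho$ acts continuously on products of two elements of ${\cal V}$. Write $u^+=u(\cdot+k)$ and $\delta u=u^+-u$, and work in a compact time interval. Pair the identity $\rho\,\delta u=\delta(\rho u)-u^+\delta\rho$ with $\delta u/k$. Since $\delta u\to0$ in ${\cal V}$, we get $k^{-1}\iint\rho|\delta u|^2\to0$. Next,
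$$\delta(\rho\beta(u))=\left(\beta(u^+)-\nabla\beta(u)\cdot u^+\right)\delta\rho+\nabla\beta(u)\cdot\delta(\rho u)+O(\rho|\delta u|^2).$$
Dividing by $k$ and letting $k\to0$, we obtain
$$\partial_t(\rho\beta)=(\beta-u\cdot\nabla\beta)\partial_t\rho+\nabla\beta\cdot\partial_t(\rho u).$$
Now insert (\ref{reg}), and use the identity $(\beta-u\cdot\nabla\beta)\dv m+\nabla\beta\cdot\Dv(u\otimes m)=\dv(\beta m)$, which holds by density for $m=\rho u\in L^3$.

\subsection*{Appendix B: Approximate solutions}

Choose smooth data with $\rho_0^\delta>0$ and $\delta\int(\rho_0^\delta)^n\le1$, converging to the given data with convergence of the energies. With $\kappa=\delta\rho^n$ and $J=\rho u-\eta\nabla\rho$, consider
$$\partial_t\rho+\dv J=-\kappa\rho,\qquad\partial_t(\rho u)+\Dv(u\otimes J)+\nabla p=\Dv S(u)-\delta|u|^4u-\kappa\rho u.$$
We run the Galerkin and vanishing diffusion steps of \cite[Sections 2, 3]{FNP}, and list what changes.

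The energy inequality has the extra dissipation $\delta|u|^6+\kappa(\frac12\rho|u|^2+\frac\gamma{\gamma-1}p)$. Multiplying the first equation by $\delta\rho^{n-1}$ gives
$$\frac1n\frac d{dt}\int\kappa+\int\kappa^2\le\int\kappa|\dv u|.$$
So $\kappa$ is bounded in $L^2(Q)$, uniformly in all parameters. At fixed $\delta$, the density is bounded in $L^\infty L^n\cap L^{2n}(Q)$, the velocity in $L^6(Q)$, and $\sqrt\eta\,\nabla\rho$ in $L^2(Q)$. These bounds replace the artificial pressure and the pressure estimate. The friction is bounded by $C\delta^{1/6}$ in $L^{6/5}(Q)$. We call $f$ its weak limit and do not identify it. The Galerkin limit is then unchanged.

As $\eta\to0$, one tests with $\nabla\Delta^{-1}(\rho-\int\rho)$, which converges uniformly, so the two new forces pass to the limit. The absorption adds the product of $\kappa\rho$, bounded in $L^{3/2}$, with $\Delta^{-1}\dv(\rho u)$, which converges strongly in $L^3$. We therefore get the usual relation
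$$\bar\mu\,(\overline{\rho\,\dv u}-\rho\,\dv u)=\overline{\rho p}-\rho\,\overline p\ge0.$$
In the balance of $\overline{\rho\log\rho}-\rho\log\rho$ the absorption has the favourable sign, since $\overline{\rho^{n+1}\log\rho}\ge\overline{\rho^{n+1}}\log\rho$ by Jensen's inequality. The density converges strongly, and the limit is a regular flow.

Finally, for every $M>0$, the energy inequality gives $\int_Q\kappa\rho\le\delta M^{n+1}T+CM^{1-\gamma}$. So $\kappa\rho$ tends to zero in $L^1(Q)$ as $\delta\to0$, and so does $\kappa\rho|u|$ by Cauchy--Schwarz. The mass stays bounded below. Hence $\rho\ge c$ on a set of measure at least $c$ for some $c>0$, and the kinetic energy controls the mean of $u$. The sizes are thus bounded, and we have an approximating sequence.

\end{document}
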